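# Depth First Search in Polylogarithmically Many Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

A depth first search (DFS) tree of an undirected graph on $n$ vertices is easy to compute when the graph fits in memory. In the semi-streaming model the edges can only be read in passes, and the memory is limited to $\tilde O(n)$ words. Khan and Mehta computed a DFS tree in $\lceil n/k\rceil$ passes using $O(nk)$ space. The best bound known for $\tilde O(n)$ space is $\tilde O(\sqrt n)$ passes, due to Chang, Farach-Colton, Hsu and Tsai.

We show that polylogarithmically many passes suffice. Our algorithm is deterministic and takes $O(\log^5 n)$ passes using $O(n\log n)$ space. A variant takes $O(\log^7 n)$ passes using only $O(n)$ space. If the stream also deletes edges, a randomized version takes $O(\log^6 n)$ passes using $\tilde O(n)$ space. The main new ingredient is a way to shrink a path separator without computing maximal sets of disjoint paths. It uses a partition of the graph into trees of logarithmic degree, which can be found in one pass.

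## 1 Introduction

Depth first search has been a basic tool of graph algorithms since the work of Tarjan [16]. In undirected graphs it underlies the classical algorithms for articulation points, bridges and planarity. This paper studies how often the edges of a graph must be read to build a DFS tree when they do not fit in memory.

In the *semi-streaming model* [9], the edges of an $n$-vertex graph arrive in an arbitrary order. The algorithm may read them several times, but it has only $\tilde O(n)$ space. Here space is counted in words of $O(\log n)$ bits, and $\tilde O$ hides factors polylogarithmic in $n$. The stream contains only insertions unless we call it a *turnstile* stream, in which edges may also be deleted.

A spanning tree can be found in one pass, but DFS trees have resisted efficient algorithms. Khan and Mehta [13] gave the first nontrivial bounds. With $O(nk)$ space they need $\lceil n/k\rceil$ passes, or $\lceil h/k\rceil$ passes if the computed tree has height $h$. They also noted, citing [8], that a polylogarithmic number of passes was regarded as hard to achieve.

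Chang, Farach-Colton, Hsu and Tsai [5] then obtained $p$ passes with $\tilde O(n^2/p^2)$ space for $p\le\sqrt n$, and with $\tilde O(n^3/p^4)$ space in turnstile streams. In both settings this gives $\tilde O(\sqrt n)$ passes with $\tilde O(n)$ space, which has remained the best bound. Recently, Cheung, Tsai and Yen [6] showed that a single pass suffices with $O(n^{3/2})$ space, whereas a single pass over a turnstile stream requires $\Omega(n^2)$ bits.

Like [5], we use the framework of the parallel DFS algorithm of Aggarwal and Anderson [1]. From them we take the reduction to path separators, the division of a separator into two families, the halving of paths, and the argument for discarding one family. Our use of low-degree trees together with a small set of exceptional vertices is in the spirit of Fürer and Raghavachari [10] and of the low-degree hierarchy of Duan and Pettie [7], although we do not use their constructions.

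### 1.1 Our Results

Our main result brings the number of passes down from $\tilde O(\sqrt n)$ to a polylogarithm.

**Theorem 1.1.** *A DFS tree of a connected undirected graph, with any prescribed root, can be computed deterministically in $O(\log^5 n)$ passes using $O(n\log n)$ space.*

The space can be reduced to that of the output, at a small cost in passes.

**Theorem 1.2.** *Such a DFS tree can also be computed deterministically in $O(\log^7 n)$ passes using $O(n)$ space.*

Thus the bound $\lceil n/k\rceil$ of [13] can be replaced by a polylogarithm already for $k=1$. Neither theorem depends on the height of the tree. For comparison, the recent algorithm for exact shortest paths with $\tilde O(n)$ space takes $n^{1/3+o(1)}$ passes [11].

The algorithm also extends to deletions.

**Theorem 1.3.** *In a turnstile stream, such a DFS tree can be computed with high probability in $O(\log^6 n)$ passes using $\tilde O(n)$ space.*

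In turnstile streams $\Omega(\log\log n)$ passes are necessary (Remark 6.1). All three algorithms run in polynomial time. We have not optimized the constants.

### 1.2 Overview

Section 2 fixes the notation. Section 3 recalls why it suffices to find a few disjoint paths whose removal leaves only components of at most half the size. Such a family is called a *separator*. We start with every vertex as a path of its own and repeatedly reduce the number of paths.

Earlier algorithms do this by computing a maximal set of disjoint paths between two families of separator paths. That step is the source of the factor $\sqrt n$ in [5]. We avoid it, using three ideas.

First, we allow two paths of the *same* family to be joined. If many paths are attached to a tree of low degree, then many pairs of them can be joined disjointly through that tree. Section 4 constructs such trees and routes paths to them. When a path cannot be routed, the obstruction is a small set of overloaded vertices, called *hubs*.

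Second, joining two paths at interior vertices cuts off a piece of each, and we must know that these pieces can be discarded. A binary search, run on all paths at once, finds for each path an initial piece that is cut off by the hubs and a route starting immediately after it.

Third, the hubs must enter the separator, and they may outnumber the joins. We show that either joins can pay for the hubs, or almost all hubs become unnecessary once some paths are set aside.

Section 5 combines these ideas and proves Theorem 1.1. Section 6 proves Theorems 1.2 and 1.3.

## 2 Preliminaries

Let $G=(V,E)$ be a connected undirected graph on $n$ vertices with a root $r$. For a disconnected graph, adding a dummy root adjacent to all vertices gives a DFS forest. A rooted spanning tree is a DFS tree if and only if every edge of $G$ joins an ancestor to a descendant. We use the following notation.

- $\lambda=\lfloor\log_2 n\rfloor+1$, so that $n<2^\lambda$, and $K=16\lambda$.
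- $T$ is the tree built so far. Initially it consists of $r$ alone.
- A *component*, unless another graph is specified, is a connected component of $G-V(T)$.
- Two disjoint vertex sets are *adjacent* if an edge joins them.
- A path may consist of one vertex, and we identify a path with its vertex set when convenient. Disjoint always means vertex-disjoint.

A spanning forest of the subgraph induced by a known vertex set can be computed in one pass and linear space.

As in [13], we maintain two invariants. When $T$ spans $G$, the first says that $T$ is a DFS tree.

> **Invariants**
>
> $\mathcal I_1$: Every edge with both ends in $T$ joins an ancestor to a descendant.
>
> $\mathcal I_2$: The neighbours in $T$ of any component lie on one root-to-leaf path of $T$.

We need two standard facts, proved in Appendix A. The first is a form of the components property of Baswana et al. [4]. The second is folklore.

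**Lemma 2.1 (Components Property).** *Let $x$ be the deepest neighbour in $T$ of a component $C$, let $y\in C$ be adjacent to $x$, and let $P$ be a path in $C$ starting at $y$. Attaching $P$ to $T$ by the edge $xy$ preserves $\mathcal I_1$ and $\mathcal I_2$.*

**Lemma 2.2 (Pairing Property).** *Consider a tree of maximum degree at most $d$ in which $t$ leaves are terminals and some vertex is not a terminal. One can find at least $(t-1)/d$ disjoint paths in it, each connecting two terminals.*

## 3 Computing DFS from Separators

Fix a component $C$. A subset of $C$ is *large* if it induces a connected subgraph and has more than $|C|/2$ vertices. Any two large sets intersect. A *separator* of $C$ is a family of disjoint paths in $C$ whose union meets every large set.

The following reduction is due to Aggarwal and Anderson [1].

**Lemma 3.1.** *Suppose that a separator with at most seven paths can be found for any component $C$ in $p$ passes and $O(s|C|)$ space, where $s\ge1$. Then a DFS tree can be computed in $O(\lambda(p+\lambda))$ passes and $O(sn)$ space.*

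*Proof.* The algorithm works in stages. In each stage all current components are treated during the same passes, so their space requirements add up to $O(sn)$.

For a component $C$, first find the separator. Then repeat the following while $C\setminus V(T)$ contains a large set. In one pass, find the component $C'$ containing that set and a spanning tree of $C'$. In another, find an edge $xy$ from $C'$ to its deepest neighbour $x$ in $T$.

Since $C'$ is large, it meets the separator. Follow its spanning tree from $y$ towards a separator vertex, and stop at the first separator vertex reached. Continue along the unvisited part of that separator path to its farther end. Attach the resulting path to $T$ using Lemma 2.1.

The unvisited part of each separator path is always a subpath, and each repetition at least halves one of these subpaths. So there are at most $7\lambda$ repetitions. Afterwards every component inside $C$ has at most $|C|/2$ vertices. Hence $T$ spans $G$ after $\lambda$ stages. ∎

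From now on we fix $C$ and ignore all edges not contained in it.

## 4 Routing through Trees of Low Degree

Suppose that a separator is divided into two families $\mathcal L$ and $\mathcal S$, and let $N=|\mathcal L|$. A vertex of $C$ is *free* if it lies on no separator path. Let $F$ be the graph induced by the free vertices. It contains no large set.

### 4.1 Tree Partition

A *tree partition* of $F$ divides its vertices into *parts*, each with a spanning tree of maximum degree at most $3\lambda$. The *rank* of a part $X$ is $\lfloor\log_2|X|\rfloor$. For each pair of adjacent parts we would like to store one edge between them, called their *link*.

**Lemma 4.1.** *In one pass and $O(\lambda|C|)$ space, we can compute a tree partition of $F$ together with a link for every pair of adjacent parts.*

*Proof.* Start with one part per vertex. When an edge joins two different parts that have no link, make it their link. Then apply the following rules for as long as possible.

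1. If two linked parts have equal rank, merge them.
2. If a part is linked to two parts of equal rank, and that rank is larger than its own, merge all three.

The one or two links involved join the spanning trees into a spanning tree of the new part. After a merge, discard the other links inside the new part and keep one link to each neighbouring part. Thus every edge read so far lies inside a part or joins two linked parts.

A merge includes two parts of the largest rank involved, so the new part has larger rank than each of its constituents. A vertex therefore takes part in fewer than $\lambda$ merges, and it gains at most two tree edges in each.

When neither rule applies, linked parts have different ranks, and each part has at most one link to each larger rank. So $O(\lambda|C|)$ links are stored at any time. ∎

### 4.2 Processing of Edges

Our basic operation is a *probe*. It receives at most one subpath of each path of $\mathcal L$. These subpaths are called *segments*. Probes are run in *series*, and the probes of a series share the following state.

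- Each part is *open* or *frozen*. All parts are open when the series begins. Frozen parts are grouped into *sinks*, each with a spanning tree.
- A *region* is a connected component of the subgraph of $F$ induced by the open parts.
- Every frozen vertex is a *port* of capacity $c$, where $c$ is a parameter of the series. If the series *uses* $\mathcal S$, then every path of $\mathcal S$ is also a port, of capacity $\lambda$.
- Each port has a *load*, initially zero. It is *full* when its load equals its capacity. A full vertex is called a *hub*.

A *route* for a segment is a path that starts in the segment, has only free vertices in its interior, and ends in a port. A segment is *waiting* until the current probe gives it a route. It *fails* if it is still waiting when the probe ends. A probe takes two passes.

**First pass: creating sinks.** Each open part keeps a list containing one edge to every waiting segment found adjacent to it. The regions are known from the links.

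Whenever the lists of a region mention $K$ different segments, choose one listed edge for each of $K$ such segments. Within the region, take a minimal tree of links that connects the parts where these edges end. Freeze the parts of this tree as a new sink. Their spanning trees and these links form the spanning tree of the sink. The $K$ chosen edges become the routes of their segments; they do not count towards any load. Delete the list entries of these segments and of the newly frozen parts.

No list ever has more than $K$ entries. After this pass, every region is adjacent to fewer than $K$ waiting segments, and all of them appear in its lists.

**Second pass: reaching ports.** Consider an edge $xy$ such that $y$ belongs to a port that is not full. Suppose that $x$ lies on a waiting segment, or in a region adjacent to a waiting segment. Give that segment a route ending with $xy$, through the region if necessary, and increase the load of the port by one. Repeat with the same edge for as long as these conditions hold.

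During this pass the regions do not change, loads only increase, and no segment becomes waiting again. Hence the probe ends with the following property.

> **Property $\mathcal P$.** Every port adjacent to a failed segment, or to a region adjacent to a failed segment, is full. Every region is adjacent to fewer than $K$ failed segments.

### 4.3 Analysis

Let $H$ be the union of the spanning trees of all sinks and all routes found in a series. We store only a spanning forest of the subgraph of $H$ on the free vertices, and the first and last edges of the latest route of each path of $\mathcal L$. This is enough to recover a route with the same first and last edges. A series therefore uses $O(\lambda|C|)$ space.

**Lemma 4.2.** *After a series of $q\ge1$ probes with vertex capacity $c$, let $Z$ be the set of hubs. Then the following hold.*

1. *There are at most $qN/K$ sinks, at most $qN/c$ hubs, and at most $qN/\lambda$ full paths of $\mathcal S$.*
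2. *Every free vertex has degree at most $c+5Kq$ in $H$.*
3. *Every connected component of $F-Z$ is adjacent to fewer than $K$ of the segments that failed in any one probe.*
4. *Suppose the series uses $\mathcal S$, and let $A$ be a segment that failed in some probe. Every path of $\mathcal S$ adjacent to $A$, or to a connected component of $F-Z$ adjacent to $A$, is full.*

*Proof.* The series finds at most $qN$ routes. Each sink accounts for $K$ of them, and each unit of load accounts for another one. This proves (1).

For (2), fix a free vertex $v$. While $v$ is open, fewer than $K$ routes per probe pass through its region, and they contribute at most $2Kq$ edges at $v$ in total. If $v$ is frozen, its sink contributes at most $3\lambda$ edges from the tree of its part, at most $K+1$ links, and at most $K$ routes from its creation. (The tree of links has at most $K$ leaves here, and at most $K+1$ in Section 6.1.) At most $c$ further routes end at $v$. The total is at most
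$$2Kq+3\lambda+2K+1+c\le c+5Kq.$$

For (3) and (4), let $A$ fail in some probe, and let $Q$ be a connected component of $F-Z$ adjacent to $A$. Consider the end of that probe, and note that full ports stay full. A vertex of $Q$ adjacent to $A$ is not a hub, so by $\mathcal P$ it is not frozen. It therefore lies in a region $R$ adjacent to $A$.

Every free vertex outside $R$ and adjacent to $R$ is frozen, and hence is a hub by $\mathcal P$. Thus $Q\subseteq R$. Both claims now follow from $\mathcal P$. ∎

## 5 Final Algorithm

We shrink the separator in *rounds*. Set
$$\Delta=600K\lambda,\qquad d=\Delta+5K\lambda=9680\lambda^2,\qquad \theta=\frac{N}{32d}.$$

**Lemma 5.1.** *Let $\mathcal L\cup\mathcal S$ be a separator with $N=|\mathcal L|\ge1$. A round takes $O(\lambda)$ passes and $O(\lambda|C|)$ space, and produces a separator satisfying one of the following.*

- **(R1)** *It has at most $3N$ paths.*
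- **(R2)** *For some $g\ge N/(48d)$, the family $\mathcal L$ is replaced by $N-g$ paths, and at most $g/2$ single vertices are added to $\mathcal S$.*
- **(R3)** *For some $g\ge N/(8\lambda)$, the family $\mathcal L$ is replaced by $N$ paths, and $g$ paths of $\mathcal S$ are each replaced by a possibly empty subpath with at most half as many vertices. At most $g/(1000\lambda)$ single vertices are added to $\mathcal S$.*

We describe the round and prove the lemma together. The round ends as soon as one of the three outcomes is reached.

### 5.1 Algorithm

**Step 1: Clearing the ends of the paths.** Compute a tree partition of $F$. Write each $P\in\mathcal L$ as $p_1,\dots,p_\ell$, starting from either end. For each $P$ keep two indices, initially $a=1$ and $b=\ell+1$.

Run a series of $\lambda$ probes that uses $\mathcal S$ and has vertex capacity $\Delta$. In each probe, every path with $a<b$ submits the segment
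$$p_a,\dots,p_j,\qquad j=\lfloor(a+b-1)/2\rfloor.$$
If the segment receives a route starting at $p_i$, set $b=i$. If it fails, set $a=j+1$. In both cases $b-a$ stays nonnegative and is at least halved, so $a=b$ at the end.

Call the vertices of $D_P=\{p_1,\dots,p_{a-1}\}$ *cleared*, and let $D=\bigcup_{P\in\mathcal L}D_P$. Each $D_P$ is a union of failed segments. Either $D_P=P$, and we call $P$ *exhausted*, or the latest route of $P$ starts at $p_a$.

Let $Z$ be the set of hubs of this series. By Lemma 4.2 there are at most $N/16$ sinks and at most $N$ full paths of $\mathcal S$. Moreover,
$$|Z|\le \frac{N}{600K},$$
and free vertices have degree at most $d$ in $H$.

We will use two operations below.

- Suppose a path with free interior connects $p_i\in P$ to $p'_j\in P'$, where $P,P'\in\mathcal L$ are distinct. To *join* $P$ and $P'$ is to replace them by the path that follows $p_\ell,\dots,p_i$, then the connecting path, and then $p'_j,\dots,p'_{\ell'}$. We always have $i\le|D_P|+1$ and $j\le|D_{P'}|+1$, so a join loses only cleared vertices.
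- To *add* a set of free vertices is to put each of them into $\mathcal S$ as a one-vertex path, unless it already lies on a path of the new family.

**Step 2: Testing the cleared vertices.** In one pass, find the connected components of the graph $G^*$ induced by $(V(F)\setminus Z)\cup D$.

**Lemma 5.2.** *If $G^*$ contains a large set, then $\mathcal L$, the full paths of $\mathcal S$, and the vertices of $Z$ form a separator.*

*Proof.* Let $B$ be a large connected component of $G^*$. It meets $D$, since $F$ contains no large set. Hence every vertex of $B$ lies in $D$ or in a connected component of $F-Z$ adjacent to $D$. By Lemma 4.2(4), every path of $\mathcal S$ adjacent to $B$ is full.

Suppose a large set $B'$ avoids the proposed separator. It meets the old separator, so it meets a path of $\mathcal S$ that is not full. It also meets $B$. Take a shortest path inside $B'$ from $B$ to the paths of $\mathcal S$. All its vertices except the last lie in $F-Z$, and therefore in $B$. So $B$ is adjacent to a path of $\mathcal S$ that is not full, a contradiction. ∎

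This separator has at most $3N$ paths, giving (R1). For the remaining steps we may assume that
$$G^*\text{ contains no large set.}\tag{$*$}$$

**Step 3: Joining at cleared vertices.** Run a separate series consisting of one probe, with all parts open again. It has vertex capacity $48K$ and does not use $\mathcal S$. Its segments are the nonempty sets $D_P$.

Suppose that at least $N/4$ segments receive routes. Attach the first vertex of each route, by the first edge of that route, to the stored forest of this series. Every tree with an attached vertex contains a sink, and there are at most $N/K$ sinks. Degrees are at most $53K$. By Lemma 2.2 we obtain
$$g\ge\frac{N/4-N/K}{53K}\ge\frac{N}{300K}$$
disjoint paths connecting distinct pairs of paths of $\mathcal L$, with no path of $\mathcal L$ used twice. Perform these joins and add $Z$.

A large set avoiding the new family would lie in $G^*$, contrary to $(*)$. Since $|Z|\le g/2$ and $g\ge N/(48d)$, this gives (R2).

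Otherwise, let $\mathcal A\subseteq\mathcal L$ consist of the paths that received no route in this step, including those with $D_P=\emptyset$. Let $Z^*$ be the union of $Z$ and the hubs of this step. Then
$$|\mathcal A|\ge\frac{3N}{4},\qquad |Z^*|\le\frac{N}{600K}+\frac{N}{48K}\le\frac{N}{24K}.$$
By Lemma 4.2(3), every connected component of $F-Z^*$ is adjacent to fewer than $K$ of the sets $D_P$ with $P\in\mathcal A$.

**Step 4: Joining through hubs.** During this step $\mathcal A$ will shrink. An *arm* is a path from a vertex of some $D_P$, with $P\in\mathcal A$, to a vertex of $Z^*$, whose interior lies in $F-Z^*$. Its interior is empty or lies in one connected component of $F-Z^*$.

Let $Y(\mathcal A)$ be the set of vertices of $Z^*$ at which some arm ends. These are the only hubs that we need to add.

**Lemma 5.3.** *Consider a family of disjoint paths that covers $Y(\mathcal A)$ and all vertices of the old separator, except possibly vertices of $D_P$ with $P\in\mathcal A$. This family is a separator.*

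*Proof.* Suppose a large set $B$ avoids the family. Then $B$ consists of free vertices and vertices of $\bigcup_{P\in\mathcal A}D_P$. It meets this union because it meets the old separator. It meets $Z\subseteq Z^*$ by $(*)$. A shortest path inside $B$ from the union to $Z^*$ is an arm. Hence $B$ meets $Y(\mathcal A)$, a contradiction. ∎

Repeat the following while $Y=Y(\mathcal A)$ has more than $\theta$ vertices. Choose a maximal family of arms subject to three conditions:

- the arms start on different paths of $\mathcal A$;
- their nonempty interiors lie in different connected components of $F-Z^*$;
- at most two of them end at any vertex.

Let $Y_2$ be the set of vertices at which two chosen arms end.

*Case 1: $|Y_2|\ge\frac23|Y|$.* The two arms at each vertex of $Y_2$ connect two paths of $\mathcal A$, and these connections are disjoint. Perform the $g=|Y_2|$ joins and add $Y\setminus Y_2$. The result is a separator by Lemma 5.3. We have $|Y\setminus Y_2|\le g/2$ and $g\ge\frac23\theta=N/(48d)$, giving (R2).

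*Case 2: $|Y_2|<\frac23|Y|$.* Remove from $\mathcal A$ every path $P$ on which a chosen arm starts, and every $P$ for which $D_P$ is adjacent to a connected component used by a chosen arm. These paths remain in $\mathcal L$. Each arm causes at most $K$ removals, so at most $2K|Y|$ paths are removed.

An arm from a remaining path to a vertex of $Y\setminus Y_2$ could have been added to the chosen family. By maximality there is no such arm, so the new $Y(\mathcal A)$ is contained in $Y_2$.

Thus $|Y|$ shrinks by a factor of at least $3/2$ in each occurrence of Case 2, and there are $O(\lambda)$ repetitions. The total number of removed paths is at most
$$2K|Z^*|\sum_{i\ge0}(2/3)^i=6K|Z^*|\le N/4.$$

Each repetition takes three passes. The first finds a spanning forest of $F-Z^*$. The second stores, for each of its trees, one edge to every adjacent $D_P$ with $P\in\mathcal A$; this takes fewer than $K$ edges per tree. The third examines the edges at $Z^*$, marks $Y(\mathcal A)$, and chooses arms greedily. An arm that violates the conditions at some moment violates them from then on, so the chosen family is maximal.

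**Step 5: Using the routes of Step 1.** If the round has not ended, then
$$|\mathcal A|\ge N/2\qquad\text{and}\qquad|Y(\mathcal A)|\le\theta.$$
We return to the forest and routes of Step 1.

Consider a path $P\in\mathcal A$ that is not exhausted. Its latest route starts at $p_a$, immediately after $D_P$. If this route has a free vertex, attach $p_a$ to the stored forest by the first edge of the route. The tree to which $p_a$ is attached contains all free vertices of the route. Call $P$ *crowded* if another path of $\mathcal A$ is attached to the same tree, and *alone* otherwise. A path whose route has no free vertex is also called alone.

At most $N/16$ paths are alone and have a route ending in a sink, because no two of them share a sink. Since $N/2-N/16\ge3N/8$, one of the following cases holds. In each case we also add $Y(\mathcal A)$, and Lemma 5.3 shows that the result is a separator.

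*At least $N/8$ paths of $\mathcal A$ are exhausted.* Delete them. Their number $g$ is at least $2\theta$ and at least $N/(48d)$, giving (R2).

*At least $N/8$ paths of $\mathcal A$ are crowded.* By Lemma 2.2, a tree with $t\ge2$ attached paths supplies at least $(t-1)/d\ge t/(2d)$ disjoint connections. Perform the resulting $g\ge N/(16d)=2\theta$ joins. This gives (R2).

*At least $N/8$ paths of $\mathcal A$ are alone and have routes ending on $\mathcal S$.* The interiors of these routes lie in different trees of the forest. At most $\lambda$ routes end on any path of $\mathcal S$. We can therefore choose $g\ge N/(8\lambda)$ of them that end on different paths of $\mathcal S$.

For each chosen route from $P$ to $Q\in\mathcal S$, replace $P$ by the path that follows $p_\ell,\dots,p_a$, then the route, and then $Q$ to its farther end. The rest of $Q$ has at most $|Q|/2$ vertices and stays in $\mathcal S$. Since
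$$\theta=\frac{N}{32d}\le\frac{\lambda g}{4d}\le\frac{g}{1000\lambda},$$
this gives (R3).

Steps 1 and 4 take $O(\lambda)$ passes, Steps 2 and 3 take $O(1)$, and Step 5 takes none. Every step uses $O(\lambda|C|)$ space. This proves Lemma 5.1. ∎

### 5.2 Correctness and Analysis

It remains to show that a small number of rounds removes a constant fraction of the paths.

**Lemma 5.4.** *A separator with $M\ge8$ paths can be turned into one with at most $(1-\frac1{128})M$ paths in $O(\lambda^2)$ rounds.*

*Proof.* Let $N_0=\lfloor M/8\rfloor\ge M/16$. Put any $N_0$ paths in $\mathcal L$ and the rest in $\mathcal S$. Run rounds while $|\mathcal L|>N_0/2$. If outcome (R1) occurs, stop, since at most $3M/8$ paths remain.

Each round of type (R2) removes more than $N_0/(96d)$ paths from $\mathcal L$. So there are $O(\lambda^2)$ such rounds. Together they add at most $N_0/2$ single vertices to $\mathcal S$.

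Give each $Q\in\mathcal S$ the weight $1+\lfloor\log_2|Q|\rfloor$. Initially the total weight is at most $\lambda M\le16\lambda N_0$. Rounds of type (R2) raise it by at most $N_0/2$ in total. A round of type (R3) with parameter $g$ lowers it by at least $g-g/(1000\lambda)\ge g/2$.

The parameters of all rounds of type (R3) therefore sum to at most $33\lambda N_0$. Each exceeds $N_0/(16\lambda)$, so there are $O(\lambda^2)$ such rounds. Together they add at most $33N_0/1000<N_0/8$ single vertices.

If (R1) never occurs, the process ends with $\mathcal L$ having lost at least $N_0/2$ paths. The rounds of type (R2) have added at most half that many paths to $\mathcal S$. Hence the number of remaining paths is at most
$$M-\frac{N_0}{4}+\frac{N_0}{8}\le\Big(1-\frac1{128}\Big)M.\qquad∎$$

Start with the separator consisting of all vertices of $C$ as one-vertex paths. After $O(\lambda)$ applications of Lemma 5.4, at most seven paths remain. This takes $O(\lambda^3)$ rounds, and hence $O(\lambda^4)$ passes and $O(\lambda|C|)$ space. Lemma 3.1 now gives our main result.

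**Theorem 1.1.** *A DFS tree of a connected undirected graph, with any prescribed root, can be computed deterministically in $O(\log^5 n)$ passes using $O(n\log n)$ space.*

## 6 Linear Space and Edge Deletions

### 6.1 Computing DFS in Linear Space

Only the links and the lists of edges need more than $O(|C|)$ space. We now avoid storing them all at once.

An *$s$-block* is a connected component of the subgraph induced by the open parts of rank at most $s$. There are no $(-1)$-blocks. We will construct a tree partition in which every $s$-block contains at most one part of rank $s$, called its *top*. Freezing parts preserves this property.

Both the construction and the creation of sinks use the following routine.

**The routine.** We are given a rank $s$, a threshold $t$, and disjoint sets called *targets*, which lie outside the $s$-blocks. Each target is active or inactive. Assume that every $s$-block has at most one top, and that every $(s-1)$-block is adjacent to fewer than $t$ active targets.

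In one pass, compute the $s$-blocks and a spanning tree on the parts of each. Divide the blocks having a top into $t$ batches of at most $\lceil|C|/t\rceil$ blocks. Make one pass for each batch. During that pass, each block of the batch stores one edge to every active target found adjacent to it, and forgets targets that become inactive.

If a block collects $t$ targets, take the minimal subtree of its spanning tree that contains the top and the $t$ parts where these edges end. *Extract* the parts of this subtree, make the $t$ targets inactive, and stop processing the block.

Afterwards every $s$-block is adjacent to fewer than $t$ active targets. Indeed, a block that kept its top has recorded all its active neighbours. Every other block is contained in an original $(s-1)$-block. The routine takes $t+1$ passes. It uses $O(|C|)$ space, since a block stores at most $\min(t,|C|)$ edges.

**The tree partition.** Start with singleton parts, all open, and consider $\rho=0,\dots,\lambda-1$ in order. First, in one pass, greedily merge adjacent pairs of parts of rank $\rho$. Then run the routine for $s=0,\dots,\rho-1$, with $t=2$ and with the remaining parts of rank $\rho$ as the active targets. Merge each extracted subtree with its two targets.

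All new parts have rank greater than $\rho$, so the property already obtained for smaller ranks is preserved. At the end of iteration $\rho$, no two parts of rank $\rho$ are adjacent to each other or to a common $(\rho-1)$-block. Hence every $\rho$-block has at most one top.

Each merge follows a tree of parts with at most three leaves, and raises the rank of all parts in it. So all degrees are at most $3\lambda$. The construction takes $O(\lambda^2)$ passes.

**The probes.** To create sinks, run the routine for $s=0,\dots,\lambda-1$, with $t=K$ and with the waiting segments as the active targets. Each extracted subtree becomes a sink, and its $K$ stored edges become routes. The subtree has at most $K+1$ leaves, as allowed in Lemma 4.2. At the end, every region is adjacent to fewer than $K$ waiting segments. This takes $O(\lambda^2)$ passes.

To reach ports, compute spanning trees of the regions and divide the regions into $K$ batches. For each batch, one pass collects its lists and another assigns routes as in Section 4.2. Direct edges from segments to ports are handled in one more pass. Loads only increase and the set of waiting segments only shrinks, so Property $\mathcal P$ still holds.

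The same batching applies to the connected components of $F-Z^*$ when we compute $Y(\mathcal A)$ and choose arms in Step 4.

A round now takes $O(\lambda^3)$ passes and $O(|C|)$ space, and its analysis is unchanged. A separator with at most seven paths is found in $O(\lambda^6)$ passes. By Lemma 3.1 we obtain the following.

**Theorem 1.2.** *A DFS tree of a connected undirected graph, with any prescribed root, can be computed deterministically in $O(\log^7 n)$ passes using $O(n)$ space.*

### 6.2 Turnstile Streams

We simulate each pass of the algorithm of Theorem 1.1 by the sampling and filtering technique of [14, 2]. Call an edge *settled* if processing it would not change the current state. Every pass of that algorithm has the following property:

> An edge is settled once it has been processed, and a settled edge remains settled for the rest of the pass.

This is immediate for computing spanning forests and deepest neighbours, for collecting lists, and for marking $Y(\mathcal A)$. In Lemma 4.1, an edge is settled when it lies inside a part or joins linked parts. When sinks are created, an edge from a segment to a part is settled when the pair is listed, the segment has a route, or the part is frozen. When routes or arms are chosen, the available choices only decrease.

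We use the $\ell_0$-sampler of Jowhari, Sağlam and Tardos [12]. In one pass over a turnstile stream and $O(\log^3 n)$ bits, it returns a uniformly random edge of the final graph, or reports that there is none. Its probability of failure or error can be made an arbitrarily small inverse polynomial in $n$. By ignoring the updates to other edges, we can restrict it to any set of edges fixed before the pass.

Let $\sigma=O(n\log^2 n)$ bound the number of bits in the state. Let $U$ be the set of edges of the final graph that are not settled. In one pass, draw $\sigma+\gamma\lambda$ independent samples from $U$, where $\gamma$ is a large constant. Then process the samples.

Any fixed state that leaves more than half of $U$ unsettled settles all the samples with probability at most $2^{-\sigma-\gamma\lambda}$. There are at most $2^\sigma$ states, and the state we reach does settle all the samples. Hence the number of unsettled edges is at least halved, except with probability $n^{-\gamma}$ and the error of the samplers.

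After $2\lambda$ repetitions every edge is settled with high probability. The state is then exactly the one obtained by reading the samples followed by all edges of the final graph. Our analysis permits any order of the edges, and repeated edges have no effect. Thus $O(\lambda)$ turnstile passes simulate one ordinary pass. A union bound over all passes gives the following.

**Theorem 1.3.** *In a turnstile stream, a DFS tree of a connected undirected graph, with any prescribed root, can be computed with high probability in $O(\log^6 n)$ passes using $\tilde O(n)$ space.*

**Remark 6.1.** The non-leaf vertices of a DFS forest cover all edges, and the forest contains a matching of at least half their number [15]. So a DFS forest gives a $2$-approximate maximum matching. Assadi et al. [3] proved that any constant-factor approximation of maximum matching in turnstile streams needs $\Omega(\log\log n)$ passes with $\tilde O(n)$ space. The same bound therefore holds for DFS. A similar reduction is used for a single pass in [6].

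## 7 Conclusion

We showed that a DFS tree of an undirected graph can be computed deterministically in polylogarithmically many passes, even with only $O(n)$ words of memory. With randomization and $\tilde O(n)$ space, the same holds for streams with deletions.

We have not determined the optimal number of passes. For turnstile streams and $\tilde O(n)$ space it lies between $\Omega(\log\log n)$ and $O(\log^6 n)$. For insertion-only streams we know of no lower bound that excludes a single pass, and our method does not improve the single-pass space bound $O(n^{3/2})$ of [6]. A natural next question is whether a constant number of passes suffices with $O(n^{1+\varepsilon})$ space for every fixed $\varepsilon>0$.

## A Omitted Proofs

*Proof of Lemma 2.1.* By $\mathcal I_2$, every neighbour of $C$ in $T$ lies on the path from $r$ to $x$. After $P$ is attached, this path and $P$ together form one root-to-leaf path. It contains both ends of every edge from $P$ to the enlarged tree, so $\mathcal I_1$ holds. It also contains every neighbour of every connected component of $C\setminus P$. Components other than $C$ have no neighbour in $P$. Hence $\mathcal I_2$ holds. ∎

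*Proof of Lemma 2.2.* Root the tree at a vertex that is not a terminal. While at least two terminals remain, choose a deepest vertex $v$ whose subtree contains at least two of them. The vertex $v$ is not a terminal, and each child subtree contains at most one terminal. So the subtree of $v$ contains at most $d$ terminals. Connect two of them through $v$, and delete the subtree. The paths obtained are disjoint. Each step deletes at most $d$ terminals and at most one remains at the end, so there are at least $(t-1)/d$ paths. ∎
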